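# Lattice trees are not mean-field in dimensions at most eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study lattice trees on $\mathbb Z^d$ with nearest-neighbor bonds, or with any other symmetric finite set of bonds. Their susceptibility is known to diverge like $(z_c-z)^{-1/2}$ in high dimensions, and for sufficiently spread-out models as soon as $d>8$. We prove that this mean-field behavior fails in every dimension $2\le d\le 8$, so the predicted upper critical dimension cannot be lowered. More generally, in every dimension and without a small parameter, we show that the mean-field bound on the susceptibility is equivalent to the square condition, and that it forces the backbone to be at most diffusive.

The main ingredients are (a) an ergodic analysis of infinite critical trees; (b) an induction on scales showing that long finite trees resemble the infinite ones; and (c) a lace expansion between the occurrences of a rare pattern.

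## 1 Introduction

### 1.1 Motivation

Lattice trees are a basic model of branched polymers. Lubensky and Isaacson [14] predicted that their upper critical dimension is $8$. This prediction has two halves: mean-field behavior should hold for $d>8$, and it should fail for $d\le8$, by logarithms when $d=8$.

Much is known about the first half. Hara and Slade [9, 10] proved it for sufficiently spread-out models with $d>8$, and for the nearest-neighbor model in high dimensions. Fitzner and van der Hofstad [8] showed that $d\ge16$ suffices in the nearest-neighbor case. These proofs verify the *square condition*, which implies mean-field behavior [3, 17].

The usual argument for the second half is that the square diagram of a random walk diverges for $d\le 8$. This is not a proof, for two reasons. The square condition was only known to be sufficient. Moreover, self-avoidance might stretch the trees so much that their own square diagram converges. We close both gaps.

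### 1.2 The model

Fix $d\ge2$ and a finite set $\Omega\subset\mathbb Z^d\setminus\{0\}$ that contains the unit vectors and is invariant under permutations and sign changes of the coordinates. A *lattice tree* $T$ is a finite tree with vertices in $\mathbb Z^d$ whose bonds $\{x,y\}$ satisfy $y-x\in\Omega$. A single vertex is allowed. Let $|T|$ be the number of bonds, and $t_n$ the number of $n$-bond trees up to translation. Define
$$G_z(x)=\sum_{T\ni0,x}z^{|T|},\qquad \chi(z)=\sum_xG_z(x)=\sum_n(n+1)^2t_nz^n,\qquad \xi_2(z)^2=\frac{\sum_x|x|^2G_z(x)}{\chi(z)}.$$
The radius of convergence $z_c$ of $\chi$ lies in $(0,1/d]$. We write $G=G_{z_c}$, and $\star$ for convolution. The *square condition* is $G^{\star4}(0)<\infty$.

In all dimensions $\chi(z)\ge c(z_c-z)^{-1/2}$ [3, 17], and in particular $\chi(z_c)=\infty$. Thus the exponent $\gamma$ equals $1/2$ in the bounded-ratio sense precisely when
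$$\chi(z)\le C(z_c-z)^{-1/2}\qquad\text{for all }z<z_c.\tag{MF}$$

### 1.3 Results

**Theorem 1.1 (No mean-field behavior for $d\le 8$).** *For $2\le d\le8$ and every $\Omega$,*
$$\limsup_{z\nearrow z_c}\,(z_c-z)^{1/2}\chi(z)=\infty,\qquad \limsup_{n\to\infty}\,n^{5/2}z_c^n\,t_n=\infty,\qquad G^{\star4}(0)=\infty.$$

This follows from a statement that holds in every dimension.

**Theorem 1.2 (Characterization of mean-field behavior).** *For $d\ge2$ and every $\Omega$, the bound (MF) holds if and only if the square condition holds. In that case $\xi_2(z)\le C(z_c-z)^{-1/4}$, and $d\ge9$.*

Combining Theorem 1.1 with [8, 9] gives the following.

**Corollary 1.3 (The upper critical dimension).** *For sufficiently spread-out lattice trees, (MF) holds if and only if $d>8$. For nearest-neighbor lattice trees, it fails for $2\le d\le8$ and holds for $d\ge16$.*

The proof gives no rate of divergence in Theorem 1.1. In particular, it does not show that $\gamma$ is strictly larger than $1/2$, as is expected for $d\le7$. We do not treat lattice animals.

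### 1.4 Relations to the literature

**Below the upper critical dimension.** Brydges and Imbrie [4] solved a continuum model of branched polymers in $d=2,3$, using a symmetry that the lattice lacks. For percolation, hyperscaling inequalities [6, 16] show that the exponents cannot all be mean-field for $d<6$. For the Ising model, Duminil-Copin and Panis [7] proved that the bubble diagram diverges for $d=3,4$. The correlation inequalities behind these results are not available for lattice trees.

**Small parameters.** The lace expansion [5, 9] and the recent approach of Duminil-Copin, Markar, Panis and Slade [18] require a small diagram. For percolation in $d>6$, Blanc-Renaudie [2] replaces smallness by a pointwise bound on the two-point function. Here we assume only (MF).

**Borrowed ideas.** That the square condition implies (MF) is due to [3, 17]; we recall a proof in Section 8. The height recursion in Section 3 follows Kozma and Nachmias [12]. Section 4 uses re-rooting invariance as in [1]. Section 5 is inspired by Lawler's treatment of random walk intersections [13], and Lemma 7.1 is a quantitative relative of the pattern theorems [11, 15].

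## 2 Overview of the proof

### 2.1 Philosophy of the proof

We assume (MF) until Section 8. The proof has five parts:

- **(a)** the square diagram receives a bounded contribution from each scale;
- **(b)** there is an infinite critical tree of which two independent copies meet only finitely often;
- **(c)** the backbone of this tree is therefore widely spread;
- **(d)** all long trees inherit this property, which gives the square condition;
- **(e)** the square condition makes the backbone at most diffusive.

The conclusions of (d) and (e) are incompatible when $d\le8$. Part (d) is needed because the two-point function also counts trees that cannot be extended to infinite ones.

**Notation.** The *weight* of a tree is $w(T)=z_c^{|T|}$, and the weight of a set of trees is the sum of their weights. The *depth* of a vertex is its distance in the tree from the root $0$.

A *$k$-arm* $\omega$ is a tree containing $0$ with a marked vertex of depth $k$. The path $X_0=0,\dots,X_k$ to this vertex is the *backbone*. Deleting its bonds leaves the *ribs* $R_0,\dots,R_k$. We identify $\omega$ with the word listing the shapes of the ribs and the steps between them. The subword from index $i$ to index $j$ is an arm $\omega[i,j]$, rooted at its first backbone vertex. Reversing an arm roots it at its last one.

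Let $Z_k(x)$ be the weight of $k$-arms with $X_k=x$, and put $|Z_k|=\sum_xZ_k(x)$. We write $Z_{k,z}$ for the same quantity at $z<z_c$.

We can split an arm at a backbone vertex, or detach a rib. Weights multiply, and ignoring the avoidance between the pieces gives an upper bound. We call this *cutting*. For example, $Z_{j+k}\le Z_j\star Z_k$.

Let $I_0=\{0,1\}$ and $I_j=[2^j,2^{j+1})\cap\mathbb Z$ for $j\ge1$, and put
$$F_j=\sum_{k\in I_j}Z_k,\qquad s_j=2^j\|F_j\|_2,\qquad\text{so that}\qquad G=\sum_jF_j.$$
Norms are those of $\ell^p(\mathbb Z^d)$. The constants $c,C$ may change from line to line.

### 2.2 Part (a): A priori bounds

Let $\rho(h)$ be the weight of trees containing $0$ and a vertex of depth at least $h$.

**Proposition 2.1 (A priori bounds).** *There is a constant $K$ such that $1\le|Z_k|\le K$ for all $k$. Moreover, $\rho(h)\le C/h$ and $\|F_j\|_\infty\le C8^{-j}$.*

Hence $\|F_j\|_1\le C2^j$ and $s_j\le C$. Using the supremum norm for the factor with the largest index, we get
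$$\|F_{j_1}\star\cdots\star F_{j_n}\|_\infty\le C_n2^{j_1+\dots+j_n-4\max_ij_i},\qquad\sum_{k+l\ge n}(Z_k\star Z_l)(x)\le Cn^{-2}.\tag{2.1}$$
Using instead the $\ell^2$ norm for the two largest indices, we get
$$\sum_{j_1,\dots,j_4}\|F_{j_1}\star\cdots\star F_{j_4}\|_\infty\le C\sum_{a\ge b}s_as_b2^{b-a}\le C\sum_js_j^2.\tag{2.2}$$

### 2.3 Part (b): Infinite trees

An *infinite arm* is an infinite word all of whose prefixes are arms. Equivalently, it is a one-ended tree containing $0$. *Two-sided arms* are defined in the same way. For a $k$-arm $\alpha$, let $[\alpha]=\{\omega:\omega[0,k]=\alpha\}$.

**Proposition 2.2 (An infinite tree with finitely many intersections).** *There are a finite measure $\mathbb Q$ on infinite arms and a shift-invariant probability measure $\mathbb P$ on two-sided arms such that:*

1. *$\mathbb Q[\alpha]\le Kw(\alpha)$ for every arm $\alpha$;*
2. *under $\mathbb P$, the future $\omega[0,\infty)$ and the reversed past $\omega(-\infty,0]$ each have law at most $C\mathbb Q$;*
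3. *$\mathbb Q\otimes\mathbb Q$-almost every pair of arms has finitely many common vertices.*

### 2.4 Part (c): Spreading of the backbone

Put $P_j(x)=\sum_{k\in I_j}\mathbb P(X_k=x)$ and $P=\sum_jP_j$. Note that $P_j\le CF_j$.

**Proposition 2.3 (Spreading).** *For each $\beta>0$ there are sets $E_j\subset\mathbb Z^d$, $j\ge3$, with $\sum_{x\notin E_j}P_j(x)\le\beta2^j$ and the following property. For every $\varepsilon>0$ there is a summable sequence $(a_j)$ such that*
$$4^j\|F_j1_{E_j}\|_2^2\le a_j+\varepsilon(s_{j-1}^2+s_j^2).\tag{2.3}$$
*Moreover, $2^j\|P_j\|_2\to0$.*

### 2.5 Parts (d) and (e): The square condition and diffusivity

**Proposition 2.4 (Square condition).** $\sum_js_j^2<\infty$.

**Proposition 2.5 (Diffusive bound).** *$\sum_{i\le k}\sum_x|x|^2Z_i(x)\le Ck^2$ for all $k\ge1$.*

We prove Propositions 2.1–2.5 in Sections 3–7, respectively.

## 3 A priori bounds: Proof of Proposition 2.1

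**Total weight.** Clearly $|Z_0|\ge1$. If $|Z_k|<1$ for some $k\ge1$, then submultiplicativity makes $\sum_i|Z_i|$ finite, by the upper bound below. This contradicts $\chi(z_c)=\infty$.

For the upper bound, cutting gives $|Z_{k,z}|^{1/2}\le\frac12(|Z_{i,z}|+|Z_{k-i,z}|)$. Averaging over $i$ gives $|Z_{k,z}|\le\chi(z)^2/(k+1)^2$. By (MF), this is bounded at $z=z_c(1-\frac12(k+1)^{-2})$. Detaching one rib at a time shows that
$$z\,\partial_z|Z_{k,z}|\le\big(k+(k+1)\chi(z)\big)|Z_{k,z}|.$$
The integral of $\chi$ from this value of $z$ to $z_c$ is at most $C/(k+1)$. Hence $|Z_k|\le K$.

**Height.** Evaluating (MF) at $z_c(1-\frac1{2n})$ gives $\sum_{T\ni0,|T|\le n}(|T|+1)w(T)\le C\sqrt n$. By dyadic summation, the trees $T\ni0$ with $|T|\ge n$ have weight at most $C_1n^{-1/2}$.

Suppose that $T$ reaches depth $3h$ and $|T|<\varepsilon h^2$. Consider the first depth in $[h,2h)$ that has fewer than $\varepsilon h$ vertices. One of these vertices has a descendant $h$ generations below it. Detaching the descendants of that vertex does not change the chosen depth. Therefore
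$$\rho(3h)\le\varepsilon h\rho(h)^2+C_1/(\sqrt\varepsilon\,h).$$
For small $\varepsilon$, induction gives $h\rho(h)\le6C_1/\sqrt\varepsilon$ when $h$ is a power of $3$. Monotonicity covers all other $h$.

**Pointwise bound.** Take an arm from $0$ to $x$ of length at least $m$, and cut it at any index in $[m/3,2m/3]$. We obtain trees rooted at $0$ and at $x$, each reaching depth $m/3$. This pair determines the arm and the index. Hence
$$(m/3-1)\sum_{k\ge m}Z_k(x)\le\rho(m/3)^2.$$
Together with $G(x)\le|Z_0|$, this gives $\|F_j\|_\infty\le C8^{-j}$. ∎

## 4 Infinite trees: Proof of Proposition 2.2

### 4.1 Limit measures

Let $\mathbb Q_n$ give mass $w(\omega)/n$ to each arm of length $1,\dots,n$. By cutting, $\mathbb Q_n[\alpha]\le Kw(\alpha)$, and this bound is summable over the arms $\alpha$ of a given length. So, along a subsequence, the masses $\mathbb Q_n[\alpha]$ converge to those of a measure $\mathbb Q$ on infinite arms. Its total mass lies in $[1,K]$.

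For every arm $\alpha$ and step $b\in\Omega$,
$$\mathbb Q(\alpha\, b\,d\omega)=z_cw(\alpha)\,1\{\alpha b\omega\text{ is an arm}\}\,\mathbb Q(d\omega).\tag{4.1}$$
Indeed, this holds for $\mathbb Q_n$ on cylinder sets up to an error $O(1/n)$. By cutting and (2.1), the $\mathbb Q_n$-mass of arms having a rib of index larger than $j$ that contains a given vertex is at most $Cj^{-2}$. So the indicator passes to the limit.

Define a measure $\mu$ on two-sided arms by joining two arms $\omega^-,\omega^+$ with a step $b$:
$$\mu=z_c\sum_{b\in\Omega}1\{\omega^-\cap(b+\omega^+)=\varnothing\}\,\mathbb Q\otimes\mathbb Q.$$
By (4.1), $\mu$ and its shift are both obtained by placing a rib $R$, with weight $w(R)$, between two $\mathbb Q$-arms. Thus $\mu$ is shift-invariant.

The same expression with $\mathbb Q_n$ has total mass $n^{-2}\sum_{j,k\le n}|Z_{j+k+1}|\ge1$. Disjointness is a decreasing intersection of events that depend on finitely many ribs. Hence $\mu$ has mass at least $1$.

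### 4.2 Near contacts

Let $\mathcal F$ be the set of pairs of infinite arms such that $\omega\cap(\omega'+y)$ is finite for every $y\in\mathbb Z^d$. We claim that $(\omega^-,\omega^+)\in\mathcal F$ for $\mu$-almost every two-sided arm.

Fix $r$. Consider disjoint $k$-arms $\alpha,\alpha'$ with given roots. Suppose that $\alpha$ has $N$ vertices within $\ell^1$-distance $r$ of $\alpha'$, at mutual distances larger than $2r$. Near each of them choose a nearest-neighbor path from $\alpha$ to $\alpha'$, of length at most $r$, with no interior vertex in either arm. These paths are disjoint.

Add any subset of the paths to $\alpha$. The new arm meets $\alpha'$ exactly in the tips of the added paths. So we can undo the operation once the lengths of these paths are known. It follows that such pairs $(\alpha,\alpha')$ have weight at most $K^2(1+z_c^r/r)^{-N}$, uniformly in $k$. Letting $k$ and then $N$ tend to infinity proves the claim.

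### 4.3 The two halves have the same local statistics

Let $\mathcal I$ be the $\sigma$-field of events for infinite arms that are invariant under moving the root. Let $f$ range over the countably many indicators that the subtree of given depth at the root has a given shape. Define $\Theta_f(\omega)$ as the upper limit, as $k\to\infty$, of the average of $f$ over all re-rootings of $\omega$ at vertices of $\omega[0,k]$. Then $\Theta=(\Theta_f)_f$ is unchanged by re-rooting and by deleting a prefix.

These averages converge almost everywhere to the conditional expectation of $f$ given $\mathcal I$. To see this, let $S_n$ be the largest of the trees $\omega[0,k]$ with at most $n$ vertices, or $\{0\}$ if there is none. Moving the root within $S_n$ does not change $S_n$. By (4.1), it does not change the weight either. So the average over $S_n$ is the conditional expectation given the events invariant under these moves. These $\sigma$-fields decrease to $\mathcal I$, and reverse martingale convergence applies.

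Next, $\Theta(\omega^-)=\Theta(\omega^+)$ holds $\mu$-almost everywhere. Suppose instead that $\Theta_f(\omega^-)<q<\Theta_f(\omega^+)$ on a set of positive measure, for some $f$ and some rational $q$. Consider the two-sided walk whose $i$th increment is the sum of $f-q$ over the vertices of the rib $R_i$. On this shift-invariant set, the walk tends to $+\infty$ in both directions. The position of its leftmost minimum then induces a nonzero, finite, translation-invariant measure on $\mathbb Z$, which is impossible. The opposite inequality is excluded in the same way.

Since $0\ne\mu\le C\mathbb Q\otimes\mathbb Q$, some level set $U$ of $\Theta$ satisfies $\mu(\omega^-,\omega^+\in U)>0$. On $U$, all the conditional expectations above are constant, so $\mathcal I$ is trivial there.

The event $\mathcal F$ is invariant under re-rooting either arm. By Section 4.2, it has positive product measure in $U\times U$. By Fubini's theorem, it has full measure there. Now replace $\mathbb Q$ by its restriction to $U$, and let $\mathbb P$ be $\mu$ conditioned on $\{\omega^-,\omega^+\in U\}$. These measures have the stated properties. ∎

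## 5 Spreading: Proof of Proposition 2.3

Let $m=2^j$ with $j\ge3$, and fix $\eta>0$. Let $\pi$ be the measure on rooted trees given by
$$\pi(T)=\frac1m\sum_{k\in I_j}\mathbb Q(\text{the tree underlying }\omega[0,k]\text{ is }T).$$
Call a vertex of $T$ a *node* if its depth is a multiple of $m/8$ smaller than $2m$, and it has a descendant $m/8$ generations below it.

Consider an arm of length $k\in I_j$ with underlying tree $T$. Its two *end parts* are $\omega[0,m/4]$ and the reversal of $\omega[k-m/4,k]$. The arm is *regular* if:

1. $\pi(T)\ge\eta m\,w(T)$;
2. both end parts $\alpha$ satisfy $\mathbb Q[\alpha]\ge\eta w(\alpha)$;
3. $T$ has at most $1/\eta$ nodes.

**Most arms are regular.** Under $\mathbb P$, with $k$ uniform in $I_j$, the arm $\omega[0,k]$ is irregular with probability at most $C\eta$. Indeed, condition 1 fails with probability at most $C\eta m\rho(m)$. By stationarity, condition 2 fails with probability at most $C\eta K$. Finally, detaching the rib that contains a node shows that the expected number of nodes is at most $C+Cm\rho(m/8)\le C$.

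**Two regular arms with the same endpoint.** Let $F_j^\eta(x)$ be the weight of regular arms ending at $x$. Then $\|F_j^\eta\|_2^2$ is the weight of pairs of regular arms with a common endpoint. Fix an integer $M$.

First consider pairs whose initial end parts share more than $M$ vertices. Cut off these parts and use condition 2. The remaining lengths lie in $I_{j-1}\cup I_j$. By Cauchy–Schwarz, these pairs have weight at most
$$\eta^{-2}\,\mathbb Q\otimes\mathbb Q(|\omega\cap\omega'|>M)\,\|F_{j-1}+F_j\|_2^2.$$
The same bound holds for the final end parts.

For the remaining pairs, fix the underlying trees $T,T'$ and count the possible endpoints $x$. In each tree, assign to $x$ its ancestor node at distance in $[m/8,m/4)$. All vertices assigned the same two nodes as $x$ lie in both final end parts of the arms to $x$. So there are at most $M/\eta^2$ possible endpoints.

If there is at least one, then $(T,T')$ satisfies the following event $\mathcal E_j$: some common vertex has depth in $I_j$ in both trees, and at most $M$ common vertices have depth at most $m/4$ in both. This event holds for two infinite arms whenever it holds for prefixes of length at least $m$. By condition 1, the remaining pairs therefore have weight at most
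$$M\eta^{-4}m^{-2}\,\mathbb Q\otimes\mathbb Q(\mathcal E_j).$$
If $\mathcal E_j$ holds, then $\mathcal E_i$ holds for at most $M$ values $i\le j-3$. So $\sum_j\mathbb Q\otimes\mathbb Q(\mathcal E_j)<\infty$. Choosing $M$ large and using Proposition 2.2(3), we obtain (2.3), for any $\varepsilon>0$, with $F_j^\eta$ in place of $F_j1_{E_j}$.

**Conclusion.** Put $E_j=\{x:F_j^\eta(x)\ge\eta F_j(x)\}$. Then $F_j1_{E_j}\le F_j^\eta/\eta$, which gives (2.3). Also
$$\sum_{x\notin E_j}P_j(x)\le C\eta m+C\sum_{x\notin E_j}F_j^\eta(x)\le C\eta m,$$
which is at most $\beta m$ for small $\eta$. Finally,
$$4^j\|P_j\|_2^2\le C4^j\|F_j1_{E_j}\|_2^2+C4^j\cdot\beta2^j\cdot8^{-j}.$$
The upper limit of the right side is at most $C\varepsilon+C\beta$, and both $\varepsilon$ and $\beta$ are arbitrary. ∎

## 6 The square condition: Proof of Proposition 2.4

We show that most long arms look, at most places, like the infinite tree. The idea is to attach a piece of the infinite tree to an arm that does not. This is cheap, and the position of the junction can be read off from the result. Since $|Z_k|\le K$, such arms must have small weight.

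### 6.1 Good indices

Fix $\beta=1/240$ and the sets $E_j$ of Proposition 2.3. A *probe* is an independent copy of the future $\omega[0,\infty)$ under $\mathbb P$.

Let $r$ be an integer. Two arms with the same root *mesh* if all their common vertices have depth at most $r$ in both. An arm is *open* if a probe meshes with it with probability at least $1/2$. Every finite arm is open once $r$ is large. By Proposition 2.2, we may and do take $r$ so large that the reversed past under $\mathbb P$ is open with probability at least $1-\beta$.

Let $m=2^j$. An index $i$ of an arm $\omega$ is:

- *$m$-open* if $\omega[i-m,i]$ exists and its reversal is open;
- *$m$-good* if it is $m$-open, $\omega[i-2m,i]$ exists, and $X_i-X_{i-k}\in E_j$ for at least half of the $k\in I_j$;
- *$m$-bad* if it is not $m$-good.

Deleting ribs keeps good indices good. Under $\mathbb P$, an index is $m$-bad with probability at most $3\beta$. By the maximal ergodic inequality, a probe satisfies the following with probability at least $7/8$:
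$$\text{for every }l,\text{ at most }l/10+2m\text{ of its indices }1,\dots,l\text{ are }m\text{-bad}.\tag{6.1}$$

We work with three powers of two: $m'$, $m=Lm'$ and $n=Lm$. An index $i\le n$ is *heavy* if, for every $l\le i$, at least $l/5-2m$ of the indices in $(i-l,i]$ are $m$-bad.

Let $S$ be the set of vertices in the ribs of index less than $i-m'$, translated by $-X_i$. The index $i$ is *clear* if
$$\sum_{v\in S}\Big(P(v)+\frac2{\log L}(P\star G)(v)\Big)\le\frac18.\tag{6.2}$$

**Lemma 6.1 (Most indices are clear).** *The weight of $n$-arms in which a given index is not clear tends to $0$ as $m'\to\infty$, uniformly in the index and in $L\ge2$.*

*Proof.* Put $\varepsilon_j=\|F_j\star G\star G\star P\|_\infty$. Expand it in terms $F_j\star F_a\star F_b\star P_c$. By (2.1), these are dominated by a summable function of $(a-j,b-j,c-j)$. For fixed differences, each term is at most a constant times $2^c\|P_c\|_2$, by Cauchy–Schwarz. So $\varepsilon_j\to0$ by Proposition 2.3. Also $\|F_j\star G\star P\|_\infty\le C2^{-j}$ by (2.1).

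Cut the arm at $i$ and at the rib containing $v$. This shows that the weighted sum, over all $n$-arms, of the left side of (6.2) is at most
$$\frac C{m'}+\frac C{\log L}\sum_{j:\,m'\le2^j\le L^2m'}\varepsilon_j.$$
Markov's inequality completes the proof. ∎

### 6.2 Attaching a probe

**Lemma 6.2 (Cost of a junction).** *Let $\mathcal H_i$ be the set of $i$-arms whose last index is heavy, $m'$-open and clear. Then $\sum_{i\le n}w(\mathcal H_i)\le C_rL^{-1/2}n$, where $C_r$ does not depend on $L$ or $m'$.*

*Proof.* Fix $\alpha\in\mathcal H_i$ and root a probe at its endpoint. Write $Y_k$ for the backbone of the probe. By openness, (6.1) and (6.2), with probability at least $1/4$ all of the following hold:

- the probe meshes with the reversal of $\alpha[i-m',i]$;
- it satisfies (6.1);
- its backbone avoids $S$;
- $\Psi:=\sum_k\sum_{v\in S}G(v-Y_k)\le\frac12\log L$.

Hence the arms of length $2n-i$ with these four properties have weight at least $c$.

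*Pruning.* In such an arm, replace each rib that meets $S$ by a single vertex. The four properties persist. The preimages of a pruned arm $\alpha'$ have total weight at most
$$w(\alpha')\prod_k\Big(1+\sum_{v\in S}G(v-Y_k)\Big)\le L^{1/2}w(\alpha').$$
So the pruned arms have weight at least $cL^{-1/2}$. Each of them satisfies (6.1) and meshes with the reversal of all of $\alpha$.

*Joining.* Take the union of $\alpha$ and $\alpha'$. The parts of the two arms within distance $r$ of the junction form a connected graph that contains all common vertices. Replace this graph by a spanning tree.

The result is an arm $\zeta$ from the root of $\alpha$ to the endpoint of $\alpha'$, with $w(\zeta)\ge w(\alpha)w(\alpha')$. Its word agrees with those of $\alpha$ and $\alpha'$ at distance more than $r$ from the junction. Its length is within $C_r$ of $2n$. Given $\zeta$ and $i$, there are at most $C_r$ possible pairs $(\alpha,\alpha')$.

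*Locating the junction.* Suppose that the same $\zeta$ arises from $i$ and from $i+l$. Count its $m$-bad indices in $(i,i+l]$. By (6.1) there are at most $l/10+4m+C_r$. By heaviness there are at least $l/5-2m-C_r$. Thus $l\le C_rm$.

Altogether, $cL^{-1/2}\sum_iw(\mathcal H_i)\le C_rmK$. Since $m=n/L$, the lemma follows. ∎

### 6.3 Induction on scales

**Lemma 6.3 (Most arms have many good indices).** *Let $\delta=1/(600K^3)$. One can choose $r$ and powers of two $m_0,L$ such that, for all $n=L^am_0$ with $a\ge2$, the $n$-arms in which more than half of the indices $1,\dots,n$ are $(n/L)$-bad have weight at most $\delta$.*

*Proof.* We choose the constants in the following order.

1. Choose $m_0\ge8$ so that the weight in Lemma 6.1 is at most $\delta/60$ for all $m'\ge m_0$.
2. Choose $r$ so that, in addition, the $m_0$-arms that are not open have weight at most $\delta/(4K^2)$.
3. Choose $L\ge64$ so that $20KC_rL^{-1/2}\le\delta/3$, with $C_r$ from Lemma 6.2.

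Say that an $m$-arm *fails* if more than half of its indices $1,\dots,m$ are not $(m/L)$-open. For $m=Lm_0$, failing arms have weight at most $\delta$, by cutting and Markov's inequality. Assume this bound for some $m=L^{a-1}m_0$. We prove the lemma for $n=Lm$. Good indices are open, so this also advances the induction.

Divide an $n$-arm into $L$ blocks of length $m$. Two given non-adjacent blocks both fail with weight at most $K^3\delta^2$. If at least $L/10$ blocks fail, then at least $L^2/200$ ordered non-adjacent pairs do. This event therefore has weight at most $200K^3\delta^2=\delta/3$. The arms in which more than $n/20$ indices are not clear also have weight at most $\delta/3$.

Consider any other arm in which more than half of the indices are $m$-bad. Call a block *heavy* if every run of consecutive blocks ending with it has a proportion at least $1/5$ of bad indices. Working from right to left, we cover the blocks that are not heavy by disjoint runs in which this proportion is below $1/5$. Hence at least $3L/10$ blocks are heavy.

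Every index in a heavy block is heavy. At least $L/5$ heavy blocks do not fail. So at least $n/10$ indices are heavy and $m'$-open, and at least $n/20$ of these are also clear. By Lemma 6.2, such arms have weight at most $(20K/n)\sum_iw(\mathcal H_i)\le\delta/3$. ∎

### 6.4 Completion of the proof

For large $J$, choose $n=L^am_0$ with $n\le2^{J-1}<Ln$, and write $m=n/L=2^j$. Consider the arms whose length lies in $I_J$.

Suppose first that $\omega[0,n]$ is exceptional in the sense of Lemma 6.3. Cutting at $n$ shows that these arms contribute at most $\delta\|F_{J-1}+F_J\|_2$ to $\|F_J\|_2$.

Otherwise, there are at least $nm/4$ pairs $(i,k)$ with $i\le n$, $k\in I_j$ and $X_i-X_{i-k}\in E_j$. Cutting at $i-k$ and $i$ bounds the contribution of these arms to $F_J$ by
$$\frac4{nm}\Big(\sum_{l\le n}Z_l\Big)\star(F_j1_{E_j})\star\Big(\sum_{l<2^{J+1}}Z_l\Big).$$
Therefore
$$s_J\le CL^4\,2^j\|F_j1_{E_j}\|_2+\delta(2s_{J-1}+s_J).$$
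Each $j$ arises from at most $\log_2L$ values of $J$, and $j\le J$. Put $A_N=\sum_{J\le N}s_J^2$. By (2.3),
$$A_N^{1/2}\le C+C_L\Big(\sum_ja_j+2\varepsilon A_N\Big)^{1/2}+3\delta A_N^{1/2}.$$
The constant $C_L$ does not depend on $\varepsilon$. Taking $\varepsilon$ small bounds $A_N$ uniformly in $N$. ∎

## 7 A lace expansion between links: Proof of Proposition 2.5

The square diagram is now finite, but it need not be small. We create a small parameter by expanding only at the occurrences of a long pattern.

Write $m_2(f)=\sum_xx_2^2f(x)$, where $x_2$ is the second coordinate. Put $\square=\|G^{\star4}\|_\infty$, which is finite by (2.2). Since $G\star G\in\ell^2$, we have $G^{\star4}(x)\to0$ as $|x|\to\infty$.

### 7.1 Links

Let $\ell$ be large and put $\lambda=z_c^{\ell+2}$. In this section $C$ does not depend on $\ell$, while $C_\ell$ may.

A *link* is a subword with $\ell$ steps, all equal to $e_1$. Its first rib consists of the two bonds in directions $\pm e_2$, and its other ribs are single vertices. Distinct links of an arm are disjoint. An arm is *link-free* if each of its links contains its first or last index. This property is preserved by cutting. Let $G^0(x)$ be the weight of link-free arms ending at $x$.

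**Lemma 7.1 (Waiting for a link).** *For all large $\ell$, we have $\|G^0\|_1\le C/\lambda$ and $m_2(G^0)<\infty$.*

*Proof.* The weight of link-free $k$-arms is submultiplicative in $k$, and at most $K$. So it suffices to show that, if this weight is at least $1/2$ for all $k\le N$, then $N\le C/\lambda$.

Take link-free arms $\alpha,\alpha'$ of lengths $i$ and $N-i$. Place the endpoint of $\alpha$ at $-r_0e_1$ and the root of $\alpha'$ at $(\ell+r_0)e_1$. Let $\Sigma=\mathbb Ze_1+\{0,\pm e_2\}$.

By (2.1), the pairs in which either arm meets $\Sigma$ at tree distance more than $r_1$ from its placed vertex have weight at most $C\sum_{x\in\Sigma}(r_1+|x|)^{-2}\le C/r_1$. The pairs that intersect have weight at most $K^2G^{\star4}((\ell+2r_0)e_1)$. Fix $r_1$ large, and then $r_0>r_1\max_{x\in\Omega}|x|$. For large $\ell$, the remaining pairs have weight at least $1/8$.

Join the rightmost vertex of $\alpha$ on the axis $\mathbb Ze_1$ to the leftmost such vertex of $\alpha'$. Add the two bonds from $0$ to $\pm e_2$. This costs a factor at least $c\lambda$, and gives an arm of length $N+\ell+O(1)$.

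The new arm contains the inserted link. Any other link meets an end or one of the boundedly many modified indices, so there are $O(1)$ links. Given the inserted link, there are $O(1)$ choices for $(i,\alpha,\alpha')$. Summing over $i$ gives $cN\lambda\le CK$. ∎

### 7.2 Derivation of the expansion

Fix $z<z_c$ and $0<t\le1$. A *chain* is an arm that begins and ends with a link, possibly the same one. Give a chain $\omega$ of length $k$ the weight $\hat w(\omega)=t^{k-\ell}z^{|\omega|-\ell-2}$. Its *displacement* is the vector from its first link to its last. Let $H(x)$ be the weight of chains with displacement $x$.

We concatenate two chains by identifying the last link of the first with the first link of the second. Weights multiply and displacements add. The result is a chain unless the second *hits* the first, meaning that they share a vertex outside the identified link. We say that $\omega'$ *first hits* $\omega$ if it hits $\omega$ but no shorter initial chain of $\omega'$ does.

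Let $H^\omega$ count the chains that do not hit $\omega$. Decomposing at the first hit gives
$$H^\omega(x)=H(x)-\sum_{\omega'\text{ first hits }\omega}\hat w(\omega')\,H^{\omega'}\big(x-\text{displacement of }\omega'\big).$$
Let $\Pi^{(N)}(x)$ be the weight of sequences $(\omega_0,\dots,\omega_N)$ of total displacement $x$, in which $\omega_0$ has exactly two links and each $\omega_i$ first hits $\omega_{i-1}$. Split a chain at its second link and iterate the identity. This gives
$$H=\delta_0+\Pi\star H,\qquad\Pi=\sum_{N\ge0}(-1)^N\Pi^{(N)}.$$
The remainder after $N$ steps is at most $\Pi^{(N)}\star H$, which tends to zero by Lemma 7.2 below. All these functions are even in $x_2$. Taking the zeroth and second moments yields
$$m_2(H)=\|H\|_1^2\,m_2(\Pi).\tag{7.1}$$

### 7.3 The diagrammatic bounds

Define
$$D=1\vee\sup_{k\ge1}k^{-2}\sum_{i\le k}m_2(Z_{i,z}),$$
which is finite because $z<z_c$. Also define
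$$\varepsilon=\lambda\ell^3+G^{\star4}(\ell e_1)+\lambda\sum_{j_1,\dots,j_4}\|G^0\star F_{j_1}\star\cdots\star F_{j_4}\|_\infty.$$
We have $\|\lambda G^0\|_1\le C$ and $\|\lambda G^0\|_\infty\le C\lambda$. So (2.2) and dominated convergence give $\varepsilon\to0$ as $\ell\to\infty$.

Put $\tilde F_j=F_{(j-3)\vee0}+\dots+F_j$. An arm of length $k\ge16$ can be cut in at least $ck^2$ ways into three arms of length at least $k/4$. Averaging over these cuts gives
$$x_2^2G_z\le CD\sum_j\kappa_j\star\tilde F_j\star\tilde F_j$$
for some probability measures $\kappa_j$; shorter arms are covered by the terms $j\le3$. Hence
$$\|(x_2^2G_z)\star G\star G\|_\infty\le CD,\qquad\lambda\|(x_2^2G_z)\star G\star G\star G^0\|_\infty\le C\varepsilon D.\tag{7.2}$$

**Lemma 7.2 (Bounds on the coefficients).** *For large $\ell$, uniformly in $z$ and $t$,*
$$\sum_N\|\Pi^{(N)}\|_1<\infty,\qquad\sum_Nm_2(\Pi^{(N)})\le C_\ell+C\varepsilon D/\lambda.$$

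*Proof.* The *body* of a chain with at least two links is the arm from the end $a$ of its first link to the start $b$ of its last link, with single vertices as end ribs. Then $\hat w(\omega)\le\lambda w(\text{body})$. This handles $N=0$, so let $N\ge1$.

**The ladder.** For $1\le i\le N$, choose a vertex $u_i$ at which $\omega_i$ hits $\omega_{i-1}$. It lies after the second-to-last link of $\omega_i$.

For $0<i<N$, write $u=u_i$ and $v=u_{i+1}$, and suppose first that both lie in ribs of the body. Let $p$ be the backbone vertex whose rib contains $u$. Let $q$ be the backbone vertex whose rib contains $v$; if the two ribs coincide, let $q$ instead be the vertex where the paths from $p$ to $u$ and $v$ separate. Cut the body into five lines as follows.

| Position of the rib of $v$ | In-legs | Middle line | Out-legs |
|---|---|---|---|
| before that of $u$ | $aq$, $up$ | *rung* $qp$ | $qv$, $pb$ |
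| the same rib | $ap$, $uq$ | *rung* $pq$ | $qv$, $pb$ |
| after that of $u$ | $ap$, $up$ | *neck* $pq$ | $qv$, $qb$ |

Necks and legs to $b$ are link-free, so they are bounded by $G^0$. The other lines are bounded by $G_z$.

If $v$ lies in the first link, use the first row with $q=a$. If $u$ lies in the last link, use the first row with $p=b$. In either case, one in-leg and one out-leg become *degenerate*. One of them is $\delta_0$, and the other is the indicator of a set of $O(\ell)$ points with $|x_2|\le1$.

The chain $\omega_0$ has two out-legs and a link-free end line from $a$ to $q$. The chain $\omega_N$ has two in-legs and a link-free end line from $p$ to $b$. By Lemma 7.1, the two end lines and the factor $\lambda$ from $\omega_N$ together contribute at most $C/\lambda$. When an end chain is degenerate, its end line is $\delta_0$, so we gain a factor $\lambda$.

The $i$th *cell* consists of the out-legs of $\omega_{i-1}$, its factor $\lambda$, and the in-legs of $\omega_i$. Summed over its interior vertices, a cell is $\lambda$ times a convolution of four lines. This convolution is evaluated at $\pm\ell e_1$ shifted by the vectors along the adjacent rungs. Necks and ends cause no shift. There are $N$ cells and $N-1$ middle lines.

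**Summing the ladder.** Distinguish one cell and bound it by its supremum, which is at most $C\lambda\ell^2$. Pair every other cell with its adjacent middle line on the side facing the distinguished cell. Sum over these middle lines from the inside out. Each pair contributes a factor bounded as follows.

- *The middle line is a rung.* The factor is $\lambda$ times the supremum of a convolution of five lines. It is at most $\varepsilon$ if the cell has no degenerate line, and at most $C\lambda\ell^2$ otherwise.
- *The middle line is a neck, and the cell has no degenerate line.* The factor is at most $\lambda\|G^0\|_1\square\le C$. If the outer side of the cell is a neck or an end, it is at most $CG^{\star4}(\ell e_1)\le C\varepsilon$.
- *The middle line is a neck, and the cell has a degenerate line.* The factor is at most $C\ell$. The degenerate line belongs to the outer chain. So either the next factor outwards is at most $C\lambda\ell^2$, or we gain $\lambda$ from a degenerate end.

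Thus every neck factor that is not at most $C\varepsilon$ combines with the next rung factor, or with an end gain, to give at most $C\varepsilon$. Each chain has boundedly many possible types. The sum over types of the product of all $N-1$ factors is therefore at most $C(C\varepsilon)^{(N-1)/2}$. This gives
$$\|\Pi^{(N)}\|_1\le C\ell^2(C\varepsilon)^{(N-1)/2}.$$

**The weighted ladder.** Follow one side of the ladder from its start to its end, using one out-leg and one in-leg of each cell and crossing all necks. The second coordinate of the total displacement is a sum over at most $3N+3$ lines, none of which is a rung. By Cauchy–Schwarz, we may place the weight $x_2^2$ on one of these lines, at a total cost $CN^2$.

If the weighted line is a leg, take its cell as the distinguished one. For a leg $G_z$, (7.2) bounds this cell by $C\varepsilon D$, or by $C\lambda\ell^2D\le C\varepsilon D$ if the cell has a degenerate line. For any other leg, the cell is bounded by $C_\ell$. A weighted neck or end line costs a factor $C_\ell$, since $m_2(G^0)<\infty$. Hence
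$$m_2(\Pi^{(N)})\le CN^2(C\varepsilon)^{(N-1)/2}\big(C_\ell+\varepsilon D/\lambda\big).$$
Both bounds are summable over $N$ when $\ell$ is large. ∎

### 7.4 Completion of the proof

Let $t=1-1/k$ with $k\ge1/\lambda$, and put $G_z^t=\sum_it^iZ_{i,z}$. Bounding a chain by its body gives
$$\|H\|_1\le1+\lambda Kk\le C\lambda k.$$
Cutting an arm at its first and last links gives
$$G_z^t\le G^0+\lambda\,G^0\star H\star G^0\star\delta_{\ell e_1}.$$
All factors are even in $x_2$. By (7.1) and Lemmas 7.1 and 7.2,
$$k^{-2}m_2(G_z^t)\le C_\ell+C\lambda^3\|G^0\|_1^2\,|m_2(\Pi)|\le C_\ell+C\varepsilon D.$$
Now $\sum_{i\le k}m_2(Z_{i,z})\le4m_2(G_z^t)$, and the values $k<1/\lambda$ contribute at most $C_\ell$ to $D$. So $D\le C_\ell+C\varepsilon D$.

Fix $\ell$ with $C\varepsilon\le1/2$. Then $D$ is bounded uniformly in $z<z_c$. Let $z\nearrow z_c$ and use the symmetry between the coordinates. ∎

## 8 Proof of the main results

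### 8.1 Consequences of (MF)

Assume (MF). Proposition 2.4 and (2.2) give the square condition.

**The dimension.** We have $\|F_j\|_1\ge2^j$, and $\sum_x|x|^2F_j(x)\le C4^j$ by Proposition 2.5. So $F_j$ has mass at least $2^{j-1}$ in a ball of radius $C2^{j/2}$. By Cauchy–Schwarz,
$$s_j^2\ge c\,4^j\cdot4^j\,2^{-jd/2}=c\,2^{j(8-d)/2}.$$
Since $\sum_js_j^2<\infty$, we must have $d\ge9$.

**The correlation length.** Cutting at a uniformly chosen index gives
$$m_2(Z_k)\le\frac{4K}{k+1}\sum_{i\le k}m_2(Z_i)\le Ck.$$
For $z<z_c$, some $k$ with $1\le k\le5\chi(z)$ satisfies $|Z_{k,z}|\le1/2$. Hence $|Z_{k,z}|\le Ce^{-ck/\chi(z)}$ for all $k$. Cutting in the middle then gives $m_2(Z_{k,z})\le Cke^{-ck/\chi(z)}$. Summing over $k$ yields $\xi_2(z)^2\le C\chi(z)\le C(z_c-z)^{-1/2}$.

### 8.2 The square condition implies (MF)

Assume the square condition, and let $z\in[z_c/2,z_c)$. Take three independent trees rooted at $0$, $re_1$ and $2re_1$, each with a marked vertex. Choose each with probability $z^{|T|}/\chi(z)$.

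By cutting, each tree contains the vertex at position $y$ relative to its root with probability at most $(G\star G)(y)$. The probability that it contains this vertex at depth more than $r_1$ is at most $\sum_{k+l>r_1}(Z_k\star Z_l)(y)$. Choose $r$ large, and then $r_1$ large. With probability at least $1/2$, the trees are disjoint and meet the segment from $0$ to $2re_1$ only at depth at most $r_1$.

Add the vertices of this segment, and enough of its bonds to obtain one tree. The branch point of the three marked vertices lies at bounded distance from $0$. So, up to translation, the map is boundedly many-to-one, and
$$\chi(z)^3\le C\sum_n(n+1)^3t_nz^n=C\,(z\chi(z))'.$$
Integrating up to $z_c$, where $\chi=\infty$, gives (MF). This completes the proof of Theorem 1.2. ∎

### 8.3 Proof of Theorem 1.1

For $d\le8$, Theorem 1.2 shows that both (MF) and the square condition fail. A bound $t_n\le Cn^{-5/2}z_c^{-n}$ would imply (MF), so it fails as well. ∎
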